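\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\renewcommand{\P}{\mathbf P}
\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\GL}{GL}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Quartic threefolds]{Quartic threefolds: the codimension of the stably rational locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

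\begin{abstract}
The complex quartic threefolds, smooth or not, that are stably rational or merely retract rational lie in a countable union of subvarieties of codimension at least $9$ in their parameter space. This bound cannot be raised beyond $11$. The proof specializes a whole family of quartics to inseparable double quadrics in characteristic $2$. It uses a criterion that requires no resolution of singularities.
\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Iskovskikh and Manin \cite{IM}, no smooth quartic $X\subset\P^4_\C$ is rational. Much less is known about stable rationality. Colliot-Th\'el\`ene and Pirutka \cite{CTP}, extending a specialization method of Voisin \cite{V1}, proved that a \emph{very general} quartic threefold is not stably rational, nor even retract rational. Totaro \cite{To} gave another proof, based on Koll\'ar's differential forms in characteristic $2$ \cite{Ko}.

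The method has since been carried to all dimensions. After work of Schreieder \cite{S2}, of Nicaise and Ottem \cite{NO} and of others, very general hypersurfaces of degree at least $5$ were treated by Hotchkiss \cite{Ho}. Very general quartics were treated by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}; see also \cite{LX}. Voisin \cite{V3} showed that a very general quartic threefold is determined, among smooth ones, by its stable birational type.

These theorems leave out a countable union of proper closed subsets of the parameter space, and they do not bound its size. In neighbouring families the exceptions are numerous. The Pfaffian cubic fourfolds are rational and form a divisor. Rational fibres can be dense in a family whose very general fibre is not stably rational \cite{HPT}. A very general cubic threefold is not stably rational \cite{EGS}, but some smooth ones are \cite{TZ}, and the diagonal decomposes along loci of codimension at most $3$ \cite{V2}. For quartic threefolds we know of no published result that excludes a divisor of stably rational members.

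We prove here that \emph{the retract rational quartic threefolds lie in a countable union of subvarieties of codimension at least $9$ in $\P^{69}$} (Theorem \ref{main}). Thus the theorem of Colliot-Th\'el\`ene and Pirutka remains true on every subvariety of codimension at most $8$, whatever conditions define it. In a very general linear system of dimension $8$, no member is stably rational (Corollary \ref{cor}).

This falls short of a complete answer in two respects. The quartics with a triple point form a family of codimension $11$ whose general member is rational, so the best bound is $9$, $10$ or $11$, and we do not determine which. We also do not decide whether some smooth quartic threefold is stably rational.

The usual method chooses one special fibre and resolves its singularities. An arbitrary subfamily need not degenerate to that fibre. We therefore let the subfamily choose its own degenerations, among the double quadrics used by Koll\'ar and Totaro. These may be reducible, or singular along curves. In \S\ref{forms} we give a criterion that applies to such fibres. It uses specialization of $R$-equivalence, a possibility noted in \cite[Remarque 1.19]{CTP}, and it is checked on formal arcs.

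In \S\ref{families} we show that the degenerations of a family of codimension at most $8$ cannot all escape the criterion. The point is that they form a closed set stable under $\GL_5$. When one singular point is too bad, we break the quadric into two hyperplanes. The bad point goes to one of them, and the criterion is applied on the other.

The computations on arcs are in Appendix \ref{arcs}, and the dimension counts are in Appendix \ref{counts}.

\medskip

An integral variety $X$ over a field is \emph{retract rational} if the identity of some nonempty open subset of $X$ factors through an open subset of an affine space. Stably rational varieties are retract rational. For a proper scheme $Y$ and a field $F$, \emph{$R$-equivalence} on $Y(F)$ is generated by the pairs $\varphi(0),\varphi(\infty)$, where $\varphi:\P^1_F\to Y$ is a morphism. A subset of an irreducible variety has \emph{codimension at least $c$} if its closure does. We write $S_d$ for the affine space of forms of degree $d$ in $x_0,\dots,x_4$, so that $\dim S_2=15$ and $\dim S_4=70$. The coordinate points of $\P^4$ are $e_0,\dots,e_4$.

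\section{Differential forms and specialization}\label{forms}

Let $k$ be an algebraically closed field. For a finitely generated extension $F$ of $k$, let $v$ be the $t$-adic valuation of $F((t))$. A continuous $q$-form on $F((t))$ is a Laurent series
\[
\eta=\sum_n t^n\Bigl(\alpha_n+\beta_n\wedge\frac{dt}{t}\Bigr),
\qquad \alpha_n\in\Omega^q_{F/k},\quad \beta_n\in\Omega^{q-1}_{F/k}.
\]
Let $\ord\eta$ be the least $n$ with $(\alpha_n,\beta_n)\neq0$, and put $\ord 0=\infty$. Then
\[
\ord(\eta\wedge\eta')\ge\ord\eta+\ord\eta',\qquad \ord(da)\ge v(a).
\]
An \emph{arc} of a $k$-variety $U$ is a $k$-morphism $\gamma:\Spec F((t))\to U$. It \emph{leaves} $U$ if it does not extend to a morphism $\Spec F[[t]]\to U$.

\begin{defi}
A form $\omega\in H^0(U,\Omega^2_{U/k})$ \emph{vanishes at infinity} if $\ord\gamma^*\omega>0$ for every arc $\gamma$ that leaves $U$.
\end{defi}

\begin{lem}\label{invariant}
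Let $Y$ be a proper $k$-scheme, $U\subset Y$ an open subscheme, and $\omega$ a $2$-form on $U$ that vanishes at infinity. Let $F/k$ be finitely generated. For $y\in Y(F)$, put $\iota(y)=y^*\omega\in\Omega^2_{F/k}$ if $y\in U(F)$, and $\iota(y)=0$ otherwise. Then $\iota$ is constant on $R$-equivalence classes.
\end{lem}

\begin{proof}
Let $\varphi:\P^1_F\to Y$ be a morphism. We may assume that its image meets $U$. Then $\varphi^*\omega$ is a rational section of the vector bundle
\[
\Omega^2_{\P^1_F/k}=\bigl(\Omega^2_{F/k}\otimes\cO\bigr)\oplus\bigl(\Omega^1_{F/k}\otimes\cO(-2)\bigr).
\]
Let $P$ be a closed point with $\varphi(P)\notin U$, and let $F'$ be its residue field. Since $k$ is perfect, the completed local ring at $P$ is $k$-isomorphic to $F'[[t]]$. Its completed module of differentials is free on $dt$ and a basis of $\Omega^1_{F'/k}$. The arc given by $\varphi$ at $P$ leaves $U$. Hence $\varphi^*\omega$ is regular at $P$, and its pullback to $\Spec F'$ is zero.

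So $\varphi^*\omega$ is a global section, that is, an element $\eta$ of $\Omega^2_{F/k}$. Its pullback to any point $P\in\P^1(F)$ is $\eta$. This pullback also equals $\iota(\varphi(P))$, whether or not $\varphi(P)$ lies in $U$.
\end{proof}

The next statement is due to Madore \cite{Ma}. We recall a proof.

\begin{lem}\label{madore}
Let $B$ be a discrete valuation ring with fraction field $L$ and residue field $F$, and let $\cX\subset\P^N_B$ be a closed subscheme. The reduction map $\cX(L)\to\cX(F)$ respects $R$-equivalence.
\end{lem}

\begin{proof}
Write a morphism $\varphi:\P^1_L\to\cX$ as $\sum_j\pi^{m_j}a_js^j$. Here $\pi$ is a uniformizer and each $a_j\in B^{N+1}$ has nonzero reduction $\bar a_j$. Consider the lower convex hull of the points $(j,m_j)$. For each edge, form the sum $\sum\bar a_js^j$ over the indices on that edge. Taking initial terms in the equations of $\cX$ shows that this sum defines a morphism from $\P^1_F$ to the special fibre. It joins the points $[\bar a_j]$ attached to the two ends of the edge. The first and last vertices give the reductions of $\varphi(0)$ and $\varphi(\infty)$.
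\end{proof}

\begin{prop}\label{criterion}
Let $A$ be a complete discrete valuation ring with fraction field $K$ and residue field $k$. Let $\cX$ be a flat projective $A$-scheme with geometrically integral generic fibre $X$. Suppose that the special fibre $Y$ has a smooth integral open subscheme $U$ with a nonzero $2$-form $\omega$ that vanishes at infinity. Then $X_{\overline K}$ is not retract rational.
\end{prop}

\begin{proof}
Suppose that it is. After a finite extension of $K$, which does not change $Y$, there are a dense open subset $X^0\subset X$, an open subset $V\subset\A^N_K$, and morphisms $X^0\to V\to X^0$ whose composite is the identity. Over $K(X)$, draw the line from the image of the generic point to a $K$-point of $V$. It shows that the generic point is $R$-equivalent in $X(K(X))$ to a point of $X(K)$.

The local ring of $\cX$ at the generic point $\xi$ of $U$ is a discrete valuation ring with fraction field $K(X)$ and residue field $F=k(U)$. By Lemma \ref{madore}, $\xi$ is $R$-equivalent in $Y(F)$ to a point $y_0\in Y(k)$. But $\iota(\xi)=\omega\ne0$ and $\iota(y_0)=0$, which contradicts Lemma \ref{invariant}.
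\end{proof}

\begin{rema}
Differential forms are combined with a universally $CH_0$-trivial resolution in \cite{To,CTP2}. The idea of replacing that hypothesis by the vanishing of the invariant on the boundary is Schreieder's \cite{S1}, in the setting of unramified cohomology.
\end{rema}

From now on $k$ has characteristic $2$. Let $T$ be a smooth locally closed subvariety of a projective space, and let $G$ be a quartic form. We always trivialize $\cO(4)$ by fourth powers. Then $dG$ is a well-defined section of $\Omega^1_T(4)$. Its zero set is the \emph{critical locus} $\Crit(G|_T)$.

Suppose that $\dim T=3$, and let $x,y,z$ be local coordinates. Subscripts denote partial derivatives. A critical point is \emph{degenerate} if $G_{xy}$, $G_{xz}$ and $G_{yz}$ vanish there. In coordinates centred at a closed degenerate point,
\begin{equation}\label{jet}
G=h^2+c+g+(\text{terms of order}\ge5),
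\end{equation}
where $\deg h\le1$, $c$ is a cubic form and $g$ is a quartic form.

\begin{defi}\label{wild}
A degenerate point is \emph{wild} if the coefficient of $xyz$ in $c$ is zero and there are nonzero vectors $u,w\in k^3$ such that
\[
c_x(u)=c_y(u)=c_z(u)=0,\qquad \partial_wc=0,\qquad(\partial_wg)(u)=0 .
\]
\end{defi}

This is a closed condition on the $4$-jet of $G$. It is invariant under linear changes of coordinates and under changes of trivialization. A change of coordinates tangent to the identity adds to $g$ a square and an element of the ideal $(c_x,c_y,c_z)$, and neither affects $(\partial_wg)(u)$. So the notion is intrinsic.

A quartic form on $\P^3$ is \emph{admissible} if its critical locus is finite and has no degenerate point. For a quadric $T\subset\P^4$ with at most one singular point, let $P(G)\subset T^{\rm sm}$ be the union of the degenerate points and of the positive-dimensional components of $\Crit(G|_{T^{\rm sm}})$.

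\begin{defi}\label{good}
A pair $(Q,G)\in S_2(k)\times S_4(k)$ is \emph{good} in each of the following two cases.

(I) The quadric $Q=0$ is a union of two distinct hyperplanes, and $G$ is admissible on at least one of them.

(II) The quadric $T=\{Q=0\}$ has at most one singular point, and that point is not critical for $G$ on $\P^4$. Moreover $G$ has no wild point on $T^{\rm sm}$, and $P(G)$ lies in a hyperplane.
\end{defi}

Goodness is unchanged by extension of algebraically closed fields. The following statement is proved in Appendix \ref{arcs}.

\begin{prop}\label{form}
Let $(Q,G)$ be good. Then $Y=\{Q=0,\ W^2=G\}\subset\P(1,1,1,1,1,2)$ has a smooth integral open subscheme with a nonzero $2$-form that vanishes at infinity.
\end{prop}

\begin{theo}\label{local}
Let $A$ be a complete discrete valuation ring with fraction field $K$ and residue field $k$. Let $\tau\neq0$ be an element of its maximal ideal. Let $(Q,G)\in S_2(A)\times S_4(A)$ have good reduction in the sense of Definition \ref{good}. If the quartic
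\[
X=\{Q^2=\tau^2G\}\subset\P^4_K
\]
is geometrically integral, then it is not retract rational over $\overline K$.
\end{theo}

\begin{proof}
The equations $\tau W=Q$ and $W^2=G$ define a closed subscheme $\cX$ of $\P(1,1,1,1,1,2)_A$ that avoids the vertex. Its fibres are complete intersections of dimension $3$, so it is flat. Its generic fibre is $X$. Apply Propositions \ref{criterion} and \ref{form}.
\end{proof}

For a smooth quadric and general $G$, this is the degeneration of \cite{Ko,To}.

\section{Quartics in families}\label{families}

\subsection{Invariant families of pairs in characteristic $2$}

Put $Q_0=x_0x_1$. The following estimates are proved in Appendix \ref{counts}.

\begin{prop}\label{estimates}
Let $\mathcal B\subset S_4$ be the set of forms $G$ such that $(Q_0,G)$ is not good. All codimensions below are taken in $S_4$.

{\rm (a)} The set $\mathcal B$ has codimension at least $6$.

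{\rm (b)} The forms $G\in\mathcal B$ for which $e_4$ is critical on $\P^4$ have codimension at least $8$.

{\rm (c)} The forms $G\in\mathcal B$ for which $e_0$ is a wild point on the hyperplane $x_1=0$ have codimension at least $12$.

{\rm (d)} Let $T$ be a quadric with at most one singular point. The forms $G\in S_4$ for which $P(G)$ spans $\P^4$ have codimension at least $9$.
\end{prop}

\begin{prop}\label{invariantfamily}
Let $V\subset S_2\times S_4$ be an irreducible closed subvariety over $k$, of codimension at most $8$. Suppose that $V$ is stable under $\GL_5$ and under multiplication of $G$ by scalars. Then $V$ contains a good pair.
\end{prop}

\begin{proof}
Assume that it contains none. The nonzero orbits of $\GL_5$ on $S_2$ are those of
\[
x_0x_1+x_2x_3+x_4^2,\qquad x_0x_1+x_2x_3,\qquad x_0x_1+x_2^2,\qquad x_0x_1,\qquad x_0^2 .
\]
Their codimensions are $0,1,3,6,10$. Let $Q$ lie in the orbit that is dense in the image of $V$, and let $e\le8$ be the codimension of this orbit. The fibre of $V$ over $Q$ has an irreducible component $V'\subset S_4$ of codimension at most $8-e$. It is a closed cone.

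We shall use the following limit three times. Write $Q=x_0x_1+q(x_2,x_3,x_4)$, and let $\rho_\lambda$ multiply $x_2,x_3,x_4$ by $\lambda$. Then $Q\circ\rho_\lambda$ tends to $Q_0$ as $\lambda\to0$. For a closed cone $C\subset V'$, let $C_0$ be the flat limit of the cones $C\circ\rho_\lambda$. It has the same dimension as $C$. Since $V$ is closed and invariant, $\{Q_0\}\times C_0\subset V$. Hence $C_0\subset\mathcal B$.

If $e\ge3$, take $C=V'$. Its codimension is at most $5$, contrary to Proposition \ref{estimates}(a). So $e\le1$, and the quadric $T=\{Q=0\}$ has at most one singular point. We show that a general $G\in V'$ satisfies (II).

Suppose that $e=1$ and $Q=x_0x_1+x_2x_3$. If the vertex $e_4$ were critical on $\P^4$ for all $G\in V'$, the same would hold on the limit of $V'$. That limit has codimension at most $7$, contrary to (b).

Suppose next that a general $G\in V'$ has a wild point on $T^{\rm sm}$. Since $\dim T=3$, there is a point $p\in T^{\rm sm}$ such that the closed cone
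\[
C=\{G\in V' : p\text{ is wild for }G\}
\]
has codimension at most $11$. Choose coordinates with $p=e_0$ and $Q=x_0x_1+q(x_2,x_3,x_4)$. In the chart $x_0=1$, the functions $x_2,x_3,x_4$ are coordinates on every quadric $x_1=\lambda^2q$, including the one with $\lambda=0$. Wildness is a closed condition on jets, so $e_0$ is wild on $x_1=0$ for every $G\in C_0$. This contradicts (c).

Finally, by (d), the set $P(G)$ lies in a hyperplane for general $G\in V'$. So $(Q,G)$ is good for general $G\in V'$, a contradiction.
\end{proof}

\subsection{The locus of retract rational quartics}

\begin{theo}\label{main}
In the projective space $\P^{69}$ of quartic hypersurfaces in $\P^4_\C$, the integral quartics that are retract rational lie in a countable union of closed subvarieties of codimension at least $9$. These subvarieties may be taken to be defined over $\Q$ and stable under $\GL_5$. In particular the same holds for the stably rational quartics.
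\end{theo}

\begin{proof}
Let $\Phi\in S_4(\C)$ define a retract rational quartic. Let $Z\subset S_{4,\Q}$ be the smallest closed subvariety defined over $\Q$ that contains the $\GL_5(\C)$-orbit of $\Phi$. It is an irreducible invariant cone. Its generic point is the image of $\Phi\circ\rho$, for a sufficiently general $\rho\in\GL_5(\C)$. Retract rationality over some extension field implies retract rationality over a finite extension \cite[Lemme 1.7]{CTP}. So the generic quartic of $Z$ is geometrically retract rational.

There are only countably many subvarieties defined over $\Q$. It therefore suffices to show that the codimension $c$ of $Z$ is at least $9$. Suppose that $c\le8$.

In $S_2\times S_4\times\A^1$ over $\Z_{(2)}$, let $\cW$ be the closure of the $\Q$-variety
\[
\{(Q,G,\tau) : \tau\ne0,\ Q^2-\tau^2G\in Z\}\ \simeq\ S_2\times Z\times\mathbb G_m .
\]
The scheme $\cW$ is integral and flat over $\Z_{(2)}$, of relative dimension $86-c$. It is stable under $\GL_5$ and under $(Q,G,\tau)\mapsto(Q,\lambda^2G,\tau/\lambda)$. It contains the line $Q=G=0$, so its intersection with $\{2=\tau=0\}$ is nonempty. Let $V\subset S_2\times S_4$ be an irreducible component of this intersection over $\overline{\F}_2$. Then $\dim V\ge85-c$. Both groups are connected, so they preserve $V$. By Proposition \ref{invariantfamily}, $V$ contains a good pair. Let $m$ be the corresponding closed point of $\cW$.

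Choose a discrete valuation ring of the function field of $\cW$ that dominates $\cO_{\cW,m}$. Extend it to a complete discrete valuation ring $A$ with algebraically closed residue field. We obtain a point $(Q,G,\tau)\in\cW(A)$ that satisfies the hypotheses of Theorem \ref{local}. Its quartic $Q^2=\tau^2G$ is a base change of the generic quartic of $Z$, so it is geometrically retract rational. This contradicts Theorem \ref{local}.
\end{proof}

\begin{cor}\label{cor}
{\rm (i)} A very general member of any irreducible subvariety of $\P^{69}_\C$ of codimension at most $8$ is not retract rational.

{\rm (ii)} A very general linear system of quartic threefolds of projective dimension $8$ has no retract rational member.

{\rm (iii)} In the $45$-dimensional moduli space of smooth quartic threefolds, the retract rational ones lie in a countable union of subvarieties of dimension at most $36$.
\end{cor}

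\begin{proof}
Part (i) is immediate. A general $\P^8$ misses a given subvariety of codimension at least $9$, which gives (ii). Part (iii) follows because the subvarieties in Theorem \ref{main} are invariant and smooth quartic threefolds have finite automorphism groups.
\end{proof}

\begin{rema}
Part (i) applies to every component of the locus of quartics with at most eight nodes, since each node imposes at most one condition.
\end{rema}

\begin{rema}
A triple point at a given place imposes $15$ linear conditions. The quartics with a triple point therefore have codimension $11$, and a general one is rational by projection from that point. So Theorem \ref{main} is false with $12$ in place of $9$.
\end{rema}

\appendix

\section{Koll\'ar's form along arcs}\label{arcs}

We prove Proposition \ref{form}. In case (I), let $T$ be a hyperplane on which $G$ is admissible, and let $\Pi$ be its intersection with the other hyperplane. Let $s$ generate $\omega_T(4)\simeq\cO_T$. In case (II), let $T$ be the quadric and put $\Pi=\emptyset$. Let $s$ be a nonzero section of $\omega_T(4)\simeq\cO_T(1)$ that vanishes on $P(G)$.

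Let $U\subset Y$ be the inverse image of $T^{\rm sm}\setminus(\Crit(G)\cup\Pi)$. It is nonempty, smooth and integral. On $U$ we have $dG=d(W^2)=0$. Wedge product with $dG$ identifies $\bigwedge^2(\Omega^1_T/dG)$ with $\omega_T(4)$ away from the critical locus. Hence $s$ defines a nonzero $2$-form $\omega$ on $U$, as in \cite{Ko}. If $s=\sigma\,dx\wedge dy\wedge dz$ in local coordinates, then
\[
\omega=\sigma\,\frac{dx\wedge dy}{G_z}=\sigma\,\frac{dy\wedge dz}{G_x}=\sigma\,\frac{dx\wedge dz}{G_y}.
\]

Let $\gamma$ be an arc of $U$, and write $v(a)$ for $v(\gamma^*a)$. Let $\theta$ be a local generator of $\omega_T$, and let $a,b$ be functions. If $s=\sigma\theta$ and $da\wedge db\wedge dG=J\theta$ on $T$, then $J\omega=\sigma\,da\wedge db$ on $U$. Thus
\begin{equation}\label{first}
\ord\gamma^*\omega\ \ge\ v(\sigma)+v(a)+v(b)-v(J)\qquad\text{if }\gamma^*J\ne0 .
\end{equation}

\begin{lem}\label{second}
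Let $x,y,z$ be coordinates on an open subset of $T^{\rm sm}$ containing the image of $\Spec F((t))$, and write $s=\sigma\,dx\wedge dy\wedge dz$. If $\gamma^*G_{xy}\neq0$, then
\[
\ord\gamma^*\omega\ \ge\ v(\sigma)+v(z)-v(G_{xy}).
\]
\end{lem}

\begin{proof}
In characteristic $2$ we have $G_{xx}=G_{yy}=0$. So $a=G_y$ and $b=z$ give $J=G_{xy}G_y$. If $\gamma^*G_y\ne0$, the claim follows from \eqref{first}. The case $\gamma^*G_x\neq0$ is symmetric. If both vanish, then $\gamma^*G_z\ne0$. Along $\gamma$, the relation $dG=0$ now gives $dz=0$. The relation $0=dG_x=G_{xy}\,dy+G_{xz}\,dz$ then gives $dy=0$. Hence $\gamma^*\omega=0$.
\end{proof}

Now let $\gamma$ leave $U$, and let $p\in T$ be its centre, which need not be a closed point. There are four cases.

\medskip
\noindent(1) \emph{The point $p$ is a critical point of $T^{\rm sm}$ that is not degenerate.}
After permuting the coordinates, $G_{xy}$ is a unit at $p$. If $p$ is closed, we may take $z(p)=0$, so that $v(z)>0$. If $p$ is not closed, we are in case (II) and $p\in P(G)$, so that $v(\sigma)>0$. In both situations Lemma \ref{second} gives $\ord\gamma^*\omega>0$.

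\medskip
\noindent(2) \emph{The point $p$ is degenerate.}
We are in case (II). Consider first any closed degenerate point, with expansion \eqref{jet}. Let $\kappa$ be the coefficient of $xyz$ in $c$. If $\kappa=0$, then $c_x,c_y,c_z$ are squares of linear forms. Their span has dimension at least $2$. Otherwise the vectors $w$ with $\partial_wc=0$ would fill a plane, one of them would satisfy $(\partial_wg)(u)=0$, and the point would be wild. So one of the following holds.

\begin{itemize}
\item[(a)] We have $\kappa\neq0$. The linear parts of $G_{yz},G_{xz},G_{xy}$ are then $\kappa x,\kappa y,\kappa z$.
\item[(b)] The forms $c_x,c_y,c_z$ have no common zero in $\P^2$.
\item[(c)] They have a single common zero $u\in\P^2(k)$. After a linear change of coordinates, $c_z=0$, $g_z(u)\ne0$ and $y(u)=0$.
\end{itemize}

In (a) the second derivatives generate the maximal ideal. In (b) and (c) the initial forms of $G_x,G_y,G_z$ have no common zero. So the degenerate points are isolated, and $p$ is closed.

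Put $\mu=\min(v(x),v(y),v(z))>0$. Since $p\in P(G)$, we have $v(\sigma)\ge\mu$. In case (a) we may assume $v(z)=\mu$. Then $v(G_{xy})=\mu$, and Lemma \ref{second} gives $\ord\gamma^*\omega\ge\mu$.

In cases (b) and (c), consider the tangent direction of $\gamma$ in $\P^2(F)$. If some partial derivative of $c$ is nonzero there, the corresponding derivative of $G$ has valuation $2\mu$. Then \eqref{first} gives $\ord\gamma^*\omega\ge\mu$. Otherwise we are in case (c) and the direction is $u$. Then $v(y)>\mu$ and $v(G_z)=3\mu$, so
\[
\ord\gamma^*\omega\ \ge\ v(\sigma)+v(x)+v(y)-3\mu\ >\ 0 .
\]

\medskip
\noindent(3) \emph{The point $p$ is the singular point of $T$.}
Take $Q=x_0x_1+x_2x_3$ and work in the chart $x_4=1$. Write $G_i=\partial G/\partial x_i$. By hypothesis and symmetry we may assume that $G_0$ is a unit at $p$. Put $\mu=\min_{i\le3}v(x_i)>0$. The sheaf $\omega_T$ is generated by $\theta=dx_0\wedge\dots\wedge dx_3/dQ$.

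Suppose that $v(x_1)>\mu$. The three pairs $(a,b)$ chosen among $x_1,x_2,x_3$ give
\[
J=x_1G_1+x_0G_0,\qquad J=x_1G_2+x_3G_0,\qquad J=x_1G_3+x_2G_0 .
\]
One of these has valuation $\mu$, and \eqref{first} gives $\ord\gamma^*\omega\ge2\mu-\mu>0$.

Suppose that $v(x_1)=\mu$. Use the coordinates $(x,y,z)=(x_2,x_3,x_1)$, with $x_0=xy/z$. Then $\theta=dx\wedge dy\wedge dz/z$, so $v(\sigma)\ge-\mu$ in the notation of Lemma \ref{second}. By the chain rule, $G_{xy}$ is the sum of $G_0/z$ and of terms of nonnegative valuation. Hence $v(G_{xy})=-\mu$, and the lemma gives $\ord\gamma^*\omega\ge\mu>0$.

\medskip
\noindent(4) \emph{The point $p$ lies on $\Pi$ and is not critical.}
We are in case (I). The double cover of $T$ is smooth above $p$, and $\omega$ is regular there. It suffices to show that $\omega$ pulls back to zero at the closed point of the arc. Take $\Pi=\{z=0\}$. If $G_x$ or $G_y$ is a unit at $p$, then $\omega$ is a multiple of $dz$, and we are done. Otherwise $p\in\Crit(G|_\Pi)$. This set is not all of $\Pi$, for then $z=G_z=0$ would be an infinite critical set on $T$. So the point above $p$ has transcendence degree at most $1$ over $k$, and every $2$-form vanishes on it.

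\medskip
This proves Proposition \ref{form}. \qed

\section{Some dimension counts}\label{counts}

We prove Proposition \ref{estimates} by the usual incidence count. Suppose that certain configurations depend on $a$ parameters and that each imposes $b$ independent conditions on a form. Then the forms that satisfy these conditions for at least an $e$-dimensional family of configurations have codimension at least $b-a+e$.

\begin{lem}\label{points}
Let $\Lambda$ be a linear subspace of dimension $r\ge2$ of a projective space, and let $p_1,\dots,p_{2r}\in\Lambda$ be in linearly general position in $\Lambda$. Then there is a quartic that vanishes at these points and has any prescribed differentials there.
\end{lem}

\begin{proof}
Fix $i$. Take linear forms $h_1,\dots,h_4$, of which only $h_1$ vanishes at $p_i$, as follows. The form $h_1$ vanishes at $r-1$ of the other points, $h_2$ vanishes at the remaining $r$, and $h_3h_4$ vanishes at all $2r-1$. The product is singular at each $p_j$ with $j\ne i$. Its differential at $p_i$ is a nonzero multiple of $dh_1$. The possible $h_1$ span the linear forms vanishing at $p_i$.
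\end{proof}

An irreducible curve spanning $\Lambda$ carries a $2r$-dimensional family of such configurations.

\subsection{Pairs of hyperplanes}

\begin{lem}\label{solid}
Write a quartic form on $\P^3$ as $f=g+zC$, where $g$ is its restriction to the plane $\Pi=\{z=0\}$ and $C$ is a cubic form.

{\rm (i)} The ternary quartics $g$ with $\Crit(g)$ infinite have codimension at least $4$. The squares have codimension $9$.

{\rm (ii)} If $\Crit(g)$ is finite, the cubics $C$ for which $f$ is not admissible have codimension at least $3$.

{\rm (iii)} If $g$ is not a square, $f$ is admissible for general $C$.
\end{lem}

\begin{proof}
(i) A critical line imposes $6$ conditions and depends on $2$ parameters. For any other critical curve, four points and Lemma \ref{points} give $8-8+4=4$. The squares form a subspace of dimension $6$ in a space of dimension $15$.

(ii), (iii) Fix any $g$, and look first outside $\Pi$. There the $2$-jet of $zC$ at a point is arbitrary, so degenerate points occur in codimension at least $6-3=3$. A critical line not in $\Pi$ requires ten coefficients of $f$ to vanish, eight of which are coefficients of $C$. This gives $8-4=4$. Cubics have independent $1$-jets at three noncollinear points, so any other critical curve not in $\Pi$ gives $9-9+3=3$.

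The critical points of $f$ on $\Pi$ are the points of $\Crit(g)$ where $C$ vanishes. Such a point is degenerate only if $C|_\Pi$ is singular there. If $\Crit(g)$ is finite, this imposes three conditions at one of finitely many points, which proves (ii). If $g$ is not a square, then $\dim\Crit(g)\le1$. For general $C$, the curve $C|_\Pi=0$ is smooth and meets $\Crit(g)$ in a finite set, which proves (iii).
\end{proof}

By (i) and (ii), the forms $f$ that are not admissible have codimension at least $3$. Those that also satisfy a given nontrivial linear condition on $g$ have codimension at least $4$.

\begin{proof}[Proof of Proposition \ref{estimates}(a), (b), (c)]
Let $\Pi=\{x_0=x_1=0\}$. Write
\[
G|_{x_0=0}=g+x_1C,\qquad G|_{x_1=0}=g+x_0C' .
\]
The linear map $G\mapsto(g,C,C')$ is surjective.

(a) Separate the cases where $\Crit(g)$ is finite, where it is infinite and $g$ is not a square, and where $g$ is a square. Lemma \ref{solid} gives the bounds $3+3$, $4+1+1$ and $9$.

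(b) Let $I$ be the set of pairs $(G,o)\in\overline{\mathcal B}\times\Pi$ with $o$ critical for $G$ on $\P^4$. This means that $o\in\Crit(g)$ and $C(o)=C'(o)=0$. Over the forms $G$ with finitely many such $o$, the set $I$ has dimension at most $64$, by (a).

If there are infinitely many such $o$, then $\Crit(g)$ is infinite, and the ternary cubics $C|_\Pi$ and $C'|_\Pi$ have a common factor. These conditions have codimension at least $4+6$, and the fibres of $I$ have dimension at most $2$. So $\dim I\le64$. The stabilizer of $Q_0$ is transitive on $\Pi$. The fibre of $I$ over $e_4$ therefore has dimension at most $62$.

(c) The expansion \eqref{jet} at $e_0$ on $x_1=0$ has quartic term $g$. Its lower terms come from monomials divisible by $x_0$, so they are independent of $f=G|_{x_0=0}$. Fix $([u],[w])\in\P^2\times\P^2$ as in Definition \ref{wild}. Degeneracy imposes $6$ conditions on the lower terms. The vanishing of the coefficient of $xyz$ imposes one more, and then $c=\sum_{i,j\ge2}a_{ij}x_ix_j^2$. The equations
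\[
\sum_ja_{ij}u_j^2=0,\qquad\sum_iw_ia_{ij}=0
\]
impose $5$ further conditions, which makes $12$.

Since $G\in\mathcal B$, the form $f$ is not admissible. If $[u]\neq[w]$, the equation $(\partial_wg)(u)=0$ is a nontrivial linear condition on $g$, and we obtain codimension at least $12+4-4=12$. If $[u]=[w]$, we obtain at least $12+3-2=13$.
\end{proof}

\subsection{Critical loci that span $\P^4$}

\begin{proof}[Proof of Proposition \ref{estimates}(d)]
Let $\ell$ be a linear form. As $q$ runs over the quadratic forms, $\ell^2q$ has an arbitrary $2$-jet at a given point outside $\ell=0$. Adding $\ell^2q$ to $G$ does not affect the critical or degenerate points on $\ell=0$.

If $P(G)$ is finite and spans $\P^4$, it contains five linearly independent degenerate points. By the preceding remark they impose $30$ independent conditions. This gives codimension at least $15$.

Otherwise, choose an irreducible curve $\Gamma\subset P(G)$. Let $\Lambda$ be its span, of dimension $r$. Choose $4-r$ points of $P(G)$ that together with $\Lambda$ span $\P^4$. The conditions at these points are independent of one another and of any condition on $dG$ along $\Lambda$. Each point is degenerate, and contributes $6-3$ to the count, or moves on a critical curve, and contributes $3-3+1$. It remains to show that $\Gamma$ contributes at least $r+5$.

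\smallskip
\emph{The case $r=1$.} The restriction of $G$ to the line is a square, which is $2$ conditions. The derivatives normal to the line are arbitrary binary cubics. So four points of $\Gamma$ impose $2$ further conditions each. Lines on $T$ depend on $3$ parameters, and the contribution is at least $7$.

\smallskip
\emph{The case $r=2$, $\Lambda\not\subset T$.} Then $\Lambda\cap T$ is a smooth conic. Cubics take independent values at seven of its points, so the two normal derivatives impose $14$ conditions. Planes depend on $6$ parameters, and the contribution is at least $8$.

\smallskip
\emph{The case $r=2$, $\Lambda\subset T$.} Such planes depend on at most one parameter. Four points of $\Gamma$ and Lemma \ref{points} give $12-(1+8)+4=7$.

\smallskip
\emph{The case $r=3$.} Six points of $\Gamma$, on the surface $\Lambda\cap T$, give $18-(4+12)+6=8$.

\smallskip
\emph{The case $r=4$.} Eight points $p_1,\dots,p_8\in T^{\rm sm}$ in linearly general position impose $24$ conditions. We claim that it is one further condition for $p_1$ to be a non-isolated critical point. The contribution is then $25-24+8=9$.

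The condition is closed, so it suffices to find one $G$ that is critical at the eight points and has $p_1$ as an isolated critical point. Projection from $p_1$ sends the other points to seven points of $\P^3$ in linearly general position. Some quadric passes through them. It contains no plane, since two planes contain at most six of the points. Let $q_4$ be the equation of the cone over this quadric. It is nonzero on some direction $w$ tangent to $T$ at $p_1$.

The quadrics through all eight points have arbitrary differentials at $p_1$, as the products $h_1h_2$ in Lemma \ref{points} show. Choose three of them, $q_1,q_2,q_3$, that restrict to local coordinates $x,y,z$ on $T$ with $w$ along the $z$-axis. Then $G=q_1q_2+q_3q_4$ is critical at all eight points. At $p_1$ the initial forms of $G_x$ and $G_y$ are $y$ and $x$. The initial form of $G_z$ is, modulo $(x,y)$, a nonzero multiple of $z^2$. So $p_1$ is an isolated critical point.
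\end{proof}

\end{document}
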